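\documentclass[10pt]{article}

\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{conj}{Conjecture}

\def\bbe{{\mathbb E}}
\def\bbp{{\mathbb P}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}
\def\pf{\noindent{\bf Proof}\quad}
\def\epf{\hfill$\Box$\medskip}

\title{Cutoff for the Karzanov--Khachiyan chain\\ on rectangular Young tableaux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Karzanov--Khachiyan chain generates a random standard Young tableau by exchanging consecutive entries. By results of Bubley, Dyer and Wilson, it mixes in $O(N^3\log N)$ steps on a shape with $N$ cells. We prove that on rectangles with comparable sides it has a cutoff at $N^3\log N/\Lambda$ steps, where $\Lambda\approx27.6$ is the lowest eigenvalue of an explicit differential operator. The proof rests on a logarithmic Sobolev inequality whose constant is sharp near the limit shape.
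\end{abstract}

\section{Statement of the results}

Let $R$ be a Young diagram with $N$ cells. A standard tableau is a bijection $T:R\to\{1,\ldots,N\}$ which increases along rows and columns. Let $\tau_iT$ be obtained by exchanging the entries $i$ and $i+1$ if the result is standard, and put $\tau_iT=T$ otherwise. One step of the chain of Karzanov and Khachiyan \cite{kk} picks $i$ uniformly and applies $\tau_i$ with probability $1/2$. The same definition applies to the linear extensions of any finite poset. The invariant law $\pi$ is uniform. We use the continuous-time version $(X_s)$ with generator
$$
\cL f=\frac{N^2}{2}\sum_{i=1}^{N-1}(f\circ\tau_i-f),
$$
so that one unit of time corresponds to about $N^3$ steps. Let $d_N(s)$ be the total variation distance between the law of $X_s$ and $\pi$, for the worst starting point.

Bubley and Dyer \cite{bd} and Wilson \cite{wil} showed that the mixing time is $O(\log N)$ for every poset. Proving conjectures of Wilson, Lacoin \cite{lac} established cutoff at $\pi^{-2}\log N$ for an antichain and for two disjoint chains of comparable lengths. Yang \cite{yang} obtained the same value for Dyck paths, that is, for rectangles with two rows. In these cases the order relations do not affect the leading term. When both sides of the rectangle grow, the relations bend the limit shape \cite{pitt}. To our knowledge, the existence of a cutoff and its location were both open in that case. We settle the two questions when the sides are comparable.

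Let $\Lambda$ be the lowest Dirichlet eigenvalue on $(0,1)$ of
\begin{equation}\label{op}
-\frac{d^2}{dt^2}+\frac{3}{4t^2(1-t)^2}.
\end{equation}
Numerically, $\Lambda\approx 27.6$.

\begin{thm}
Fix $B\geq1$. Let $R$ be a rectangle with $m$ rows and $n$ columns, where $B^{-2}\leq m/n\leq B^2$. Then for every $\varepsilon\in(0,1)$, as $N=mn\to\infty$,
$$
d_N\Big(\frac{1-\varepsilon}{\Lambda}\log N\Big)\to1,\qquad
d_N\Big(\frac{1+\varepsilon}{\Lambda}\log N\Big)\to0.
$$
\end{thm}

The constant does not depend on the aspect ratio. Dropping the potential in \eqref{op} would give back the value $\pi^2$ of the earlier results. By \cite{csc}, a lazy chain and its continuous-time version have a cutoff simultaneously, at corresponding times. Hence:

\begin{coro}
Under the same assumptions, the discrete-time chain has a cutoff at $N^3\log N/\Lambda$ steps.
\end{coro}

Write $H(\cdot|\cdot)$ for relative entropy. For a law $\mu$ on tableaux, put
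$$
H(\mu)=H(\mu|\pi),\qquad
D(\mu)=N^2\sum_{i=1}^{N-1}\sum_T\Big(\sqrt{\mu(T)}-\sqrt{\mu(\tau_iT)}\Big)^2.
$$
Since $(u-v)\log(u/v)\geq4(\sqrt u-\sqrt v)^2$, the law $\mu_s$ of $X_s$ satisfies
\begin{equation}\label{diss}
\frac{d}{ds}H(\mu_s)\leq-D(\mu_s).
\end{equation}
The first step of the proof is an inequality valid for all shapes.

\begin{thm}
For every Young diagram and every law $\mu$ on its standard tableaux, $H(\mu)\leq52\,D(\mu)$.
\end{thm}

To prove it, we remove the cells one at a time and compare the entropies of two successive removals. On a rectangle, the content of the removed cell is asymptotically semicircular. This lets us replace $52$ by any number larger than $1/\Lambda$, provided that no corner strays from the support of the semicircle law. Such corners are excluded by a monotone coupling, together with the description of the diagonals as Jacobi ensembles \cite{mar}.

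Section 2 contains the entropy computation and proves Theorem 2. Section 3 describes the corners of the subdiagrams of a tableau. Theorem 1 is proved in Section 4, and Section 5 discusses what remains open.

\section{Two successive removals}

\subsection{Exact formulas}

Let $a_i$ be the cell with entry $i$, and $\lambda_i=\{a_1,\ldots,a_i\}$. The content $c_a$ of a cell is its column index minus its row index, and we put $x_a=c_a/\sqrt N$. When a size $i$ is understood, we write
$$t=i/N,\qquad\sigma^2=t(1-t).$$
A corner of a diagram $\lambda$ is a removable cell. Under $\pi$, the sequence $\lambda_N,\lambda_{N-1},\ldots$ is a Markov chain. It removes the corner $a$ with probability $p_a=f^{\lambda\setminus a}/f^\lambda$, where $f^\lambda$ is the number of standard tableaux. We also regard $p=p_\lambda$ as a law on the points $x_a$. Kerov's form of the hook formula \cite{ker} states that if $|\lambda|=i$, then
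\begin{equation}\label{kerov}
z\prod_{a\in\lambda}\Big(1-\frac1{(z-c_a)^2}\Big)=z-\sum_{a\ {\rm corner}}\frac{ip_a}{z-c_a}.
\end{equation}

For $i\geq2$, let $P$ be the law of the first two cells $(a,a')$ removed from $\lambda$. If $a'$ is a corner of $\lambda$, put $b=a'$ and $\xi=0$. Otherwise $a'$ is adjacent to $a$, and we put $b=a$ and $\xi=c_a-c_{a'}=\pm1$. The move $\tau=\tau_{i-1}$ exchanges $a$ and $b$ and preserves $P$, so both have law $p$.

For distinct corners write $d=c_a-c_b$, so that $|d|\geq2$, and put $\partial\psi=(\psi_a-\psi_b)/(x_a-x_b)$. For a function $\rho$ on the corners with $\int\rho\,dp=0$, put
$$
\chi^2=\int\rho^2dp,\qquad \cE=\sum_{a\neq b}p_ap_b(\partial\rho)^2.
$$

\begin{lem}
We have $p_a\geq1/i$ and $P(\xi\neq0)\leq\max_ap_a$. If $r=1+\rho$ and $Z=\bbe_P[r_ar_b]$, then
\begin{equation}\label{Z}
\frac{\chi^2}{t}+\frac{\cE}2\leq N(1-Z)\leq\frac{2\chi^2}{t}+2\cE.
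\end{equation}
For every function $\psi$ on the corners,
\begin{equation}\label{A}
A(\psi):=\sqrt N\,\bbe_P[\xi\psi_a]=\frac{i}{i-1}\Big(\frac1t\int x\psi\,dp-\frac12\sum_{a\neq b}p_ap_b\frac{d^2}{d^2-1}\,\partial\psi\Big).
\end{equation}
\end{lem}

\pf
Put $\kappa_a=ip_a$. Removing $a$ multiplies \eqref{kerov} by $(z-c_a)^2/((z-c_a)^2-1)$. Taking residues, we find that the weight $\kappa_b$ of another corner becomes $\kappa_bd^2/(d^2-1)$. The weights $\kappa^\pm\geq0$ of the cells of contents $c_a\pm1$ satisfy
$$
\kappa^-+\kappa^+=\kappa_a-1-\sum_{b\neq a}\frac{\kappa_b}{d^2-1},\qquad
\kappa^--\kappa^+=c_a-\sum_{b\neq a}\frac{\kappa_bd}{d^2-1}.
$$
The probability $P(a,a')$ is $\kappa_a/(i(i-1))$ times the new weight of $a'$. The first identity gives the first two assertions, and also
$$
1-Z=\frac{\chi^2}{i-1}+\frac{i}{2(i-1)}\sum_{a\neq b}p_ap_b\frac{(\rho_a-\rho_b)^2}{d^2-1},
$$
whence \eqref{Z}. The second identity gives \eqref{A} after symmetrization.
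\epf

\subsection{Proof of Theorem 2}

Fix a law $\mu$. We write $\bbe$ for the expectation under $\mu$, and $H,D$ for $H(\mu),D(\mu)$. Let $\cF_i$ be generated by $a_{i+1},\ldots,a_N$. For $i\geq2$, condition on $\cF_i$, which determines $\lambda=\lambda_i$. Let $Q$ be the conditional law of $(a_i,a_{i-1})$, let $q,q'$ be the laws of $a,b$ under $Q$, and let $\bar q=(q+q')/2$. From now on we take $r=\bar q/p$ and $\rho=r-1$. Put
$$
P^r=\frac{r_ar_b}{Z}P,\qquad k=H(Q|P^r),\qquad h^2=\sum\big(\sqrt Q-\sqrt{Q\circ\tau}\big)^2,
$$
$$
J=\bbe_Q(\log r_a-\log r_b)^2,\qquad U=\chi^2+\cE+Nk.
$$
These are $\cF_i$-measurable variables. We show the index $i$ only when needed, and $\sum_i$ runs over $2\leq i\leq N$. Taking marginals decreases the Hellinger distance, so
$$\sum_i\bbe h^2\leq D/N^2.$$

Let $e_i=\bbe H(q|p)$ and $e_1=0$. The chain rule gives $H=\sum_ie_i$ and $\bbe H(Q|P)=e_i+e_{i-1}$. By the definitions,
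$$
H(Q|P)-2H(q|p)=k-\log Z-2H(q|\bar q)-\bbe_Q[\log r_a-\log r_b].
$$
Here $H(q|\bar q)\leq\sum(q-\bar q)^2/\bar q\leq h^2$. The function in the last expectation is odd under $\tau$, so by Cauchy--Schwarz this expectation is at most $h\sqrt J$ in absolute value. Therefore
\begin{equation}\label{key}
e_{i-1}-e_i\geq\bbe\big[k+(1-Z)-2h^2-h\sqrt J\,\big].
\end{equation}
Since $r\log^2r\leq\rho^2$, we have $J\leq4\chi^2$. The same estimates give
\begin{equation}\label{qq}
|H(q|p)-H(\bar q|p)|\leq h^2+h\chi.
\end{equation}

Sum \eqref{key} over $i$. The left side becomes $-e_N\leq0$. By \eqref{Z}, the number $V=\sum_i\bbe U$ satisfies $V\leq4D/N+4\sqrt{DV}$. Hence
\begin{equation}\label{U}
\sum_i\bbe U\leq25D.
\end{equation}
Finally $H(\bar q|p)\leq\chi^2$, so \eqref{qq} gives $H(q|p)\leq2\chi^2+2h^2$. Theorem 2 follows.\epf

The comparison of a joint entropy with that of its marginals through the quantity $Z$ is in the spirit of entropic independence \cite{ajk}.

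\subsection{Adjacent entries}

From now on $R$ is a rectangle as in Theorem 1, so that $|x_a|\leq B$. We put $y=(n-m)/\sqrt N$. The letters $c,C$ denote positive constants independent of $N$.

The order relations act on the dynamics through $\xi$. For a function $\varphi$, the identity $\sqrt NZ\,\bbe_{P^r}[\xi\varphi_a]=A(\varphi r^2)$ yields
\begin{align}
\sqrt N(\bbe_Q-\bbe_P)[\xi\varphi_a]={}&\sqrt N(\bbe_Q-\bbe_{P^r})[\xi\varphi_a]+2A(\varphi\rho)\nonumber\\
&+\sqrt N(1-Z)\bbe_{P^r}[\xi\varphi_a]+A(\varphi\rho^2).\label{adj}
\end{align}

\begin{lem}
Let $\varphi$ be a fixed polynomial in $x$. The first two terms on the right of \eqref{adj} are $O(\sqrt U/t)$, and the last two are $O(U/t)$. Moreover $\|Q-P\|_1\leq C(\sqrt U+U)$.
\end{lem}

\pf
Use Pinsker's inequality for the first term and \eqref{Z} for the third. For the other two, use \eqref{A}, Cauchy--Schwarz and $\partial(\rho^2)=(\rho_a+\rho_b)\partial\rho$. Finally $\|Q-P^r\|_1\leq\sqrt{2k}$ and $\|P^r-P\|_1\leq2\bbe_P|r_ar_b-1|\leq4\chi+2\chi^2$.
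\epf

\section{The law of the corners}

\subsection{Concentration}

Let ${\rm dist}$ be the graph distance defined by the moves $\tau_i$. The diameter is at most $N^2$. The next lemma is a consequence of the coupling of \cite{bd,wil}, which we recall.

\begin{lem}
Consider the chain on any poset with $N$ elements, and let $f$ be $L$-Lipschitz. Then $e^{s\cL}f$ is $Ce^{-cs}L$-Lipschitz. For every deterministic starting point and all $s,u\geq0$,
$$
\bbp\big(|f(X_s)-\bbe f(X_s)|\geq uN^{3/2}L\big)\leq2e^{-cu^2}.
$$
The same bound holds under $\pi$, and for every law $\mu$,
$$
\bbe_\mu|f-\bbe_\pi f|\leq CN^{3/2}L\sqrt{1+H(\mu)}.
$$
\end{lem}

\pf
Put $\ell_j=\cos(j/N-1/2)$. Join two linear extensions which differ by exchanging the entries $i<j$ by an edge of length $\ell_i+\cdots+\ell_{j-1}$. Such an exchange is a product of $2(j-i)-1$ legal moves, so the resulting metric is comparable to ${\rm dist}$. Apply the same moves to both ends of the edge, except that when $j=i+1$ the move $\tau_i$ is applied to one end at a time. The drift of the distance is at most
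$$
\tfrac{N^2}2(\ell_{i-1}-\ell_i-\ell_{j-1}+\ell_j)=-N^2\big(1-\cos\tfrac1N\big)(\ell_i+\cdots+\ell_{j-1}).
$$
This gives the first assertion. The martingale $v\mapsto e^{(s-v)\cL}f(X_v)$ then has jumps at most $CL$ and predictable quadratic variation at most $CN^3L^2$. Freedman's inequality gives the tail bound, since only $u\leq\sqrt N$ matters. Let $s\to\infty$ to get it under $\pi$. The last assertion follows from the entropy inequality.
\epf

\subsection{The semicircle law}

Let $S_\lambda(z)=\int(z-x)^{-1}dp_\lambda(x)$. We say that $\lambda$ is {\em $\gamma$-regular} if $\gamma\leq t\leq1-\gamma$ and
\begin{equation}\label{loop}
|\sigma^2S_\lambda(z)^2-(z-ty)S_\lambda(z)+1|\leq\gamma\quad\hbox{for }\im z\geq\gamma,\ |z|\leq B+1.
\end{equation}
The left side vanishes for the semicircle law $\nu_t$ with centre $ty$ and radius $2\sigma$. For squares, the convergence to this law is due to Pittel and Romik \cite{pitt}. We need a rate, which we get from a loop equation of the kind used in \cite{bgg}.

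\begin{lem}
There is $\alpha\in(0,1/8)$ with the following property. Suppose that $N^{-1/2}\leq\theta=\theta_N\to0$ and $H(\mu)\leq N\theta^2$, and put $\gamma=\theta^\alpha$. Then for large $N$, with $\mu$-probability at least $1-\gamma$, all the $\lambda_i$ with $\gamma\leq t\leq1-\gamma$ are $\gamma$-regular.
\end{lem}

\pf
By \eqref{kerov},
\begin{equation}\label{Y}
Y_\lambda(z):=z\prod_{a\in\lambda}\Big(1-\frac1{N(z-x_a)^2}\Big)=z-tS_\lambda(z).
\end{equation}
Let $S^+_\lambda$ be the Stieltjes transform of the law of $x_{a_{i+1}}$ under $\pi$, given $\lambda_i=\lambda$. Apply \eqref{Y} to the diagram obtained by rotating $R\setminus\lambda$ by a half turn. Since $Y_R(z)=z-1/(z-y)$, we get
$$
Y_\lambda(z)\big(z-y-(1-t)S^+_\lambda(z)\big)=z(z-y)-1.
$$
Consequently the left side of \eqref{loop} equals $(1-t)|Y_\lambda(S_\lambda^+-S_\lambda)|$.

Fix $i$ and $z$ in the ranges considered. Adding a cell changes $Y_\lambda(z)$ by $O(\gamma^{-3}/N)$. So the average of $Y_{\lambda_j}(z)$ over $i-\sqrt\theta N\leq j\leq i$ is within $C\gamma^{-3}\sqrt\theta$ of $Y_{\lambda_i}(z)$. This average is $C\gamma^{-3}\theta^{-1/2}N^{-2}$-Lipschitz. By Lemma 3,
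$$
\bbe_\mu|Y_{\lambda_i}-\bbe_\pi Y_{\lambda_i}|\leq C\gamma^{-3}\sqrt\theta,
$$
and the same holds with $\pi$ in place of $\mu$.

Now $\im Y_\lambda\geq\gamma$, and on this half-plane $S_\lambda$ and $S^+_\lambda$ are $\gamma^{-C}$-Lipschitz functions of $Y_\lambda$. Moreover $\bbe_\pi S^+_{\lambda_i}=\bbe_\pi S_{\lambda_{i+1}}$. So the left side of \eqref{loop} has $\mu$-expectation at most $\gamma^{-C}\sqrt\theta$. For each tableau it is also $\gamma^{-C}$-Lipschitz in $(t,z)$. These exponents $C$ are absolute. If $\alpha$ is small enough, we conclude by Markov's inequality and a union bound over a grid whose mesh is a fixed power of $\gamma$.
\epf

\subsection{The sides of the rectangle}

The supports of the laws $\nu_t$ fill the ellipse $(x-ty)^2\leq4t(1-t)$. For $-m\leq x\sqrt N\leq n$, write this condition as $t_-(x)\leq t\leq t_+(x)$. Note that $t_-(0)=0$.

We use one fact about a uniform tableau. If $a$ is a cell of the first row, and $x_a$ stays away from $0$, $y$ and $n/\sqrt N$, then
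\begin{equation}\label{edge}
T(a)/N-t_-(x_a)\to0\quad\hbox{in probability}.
\end{equation}
This is the boundary value of the limit shape of \cite{pitt}. It also follows from \cite[Theorems 3 and 4]{mar}. By these theorems, once the entries are replaced by the order statistics of $N$ uniform variables, the diagonal through $a$ is a Jacobi ensemble with weight $u^{c_a}(1-u)^{|n-m-c_a|}$. Its smallest point converges to the lower edge of the limiting spectrum \cite{joh}, which is $t_-(x_a)$.

\begin{lem}
For every $\delta>0$ there is $s_0$ such that the following holds for large $N$, every starting point and every $s\geq s_0$. With probability at least $1-e^{-c\sqrt N}$,
\begin{equation}\label{sides}
t_-(x_a)-\delta\leq X_s(a)/N\leq t_+(x_a)+\delta\quad\hbox{for all }a\in R.
\end{equation}
\end{lem}

\pf
Entries increase along diagonals, so it suffices to consider the four sides. Transposition and rotation by a half turn respect the dynamics and the ellipse. Thus we only need the lower bound on the first row.

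{\em Equilibrium.} Let $F=N^{-1/2}\sum|T(a)/N-t_-(x_a)|$, the sum being over the first row. By \eqref{edge}, $\bbe_\pi F\to0$. Only $O(\sqrt N)$ moves affect $F$, so $\sum_i(F\circ\tau_i-F)^2\leq CN^{-5/2}$. Theorem 2 and Herbst's argument give
$$\pi(F\geq\bbe_\pi F+u)\leq e^{-cu^2\sqrt N}.$$
If $T(a)/N\leq t_-(x_a)-\delta/2$ somewhere on the first row, then $x_a\geq c$, and the $c\sqrt N$ preceding cells deviate by at least $\delta/4$. Hence $F\geq c$. So this event has $\pi$-probability at most $e^{-c\sqrt N}$.

{\em Monotonicity.} Encode a tableau by the word which lists the rows of $a_1,\ldots,a_N$. We allow additional letters $m+1$, called blanks, which are subject to no constraint. For $0\leq j\leq m$, let $n_j(i)$ be the number of letters $\leq j$ among the first $i$. Order the words by comparing all the $n_j(i)$. The dynamics may be realized as follows: at each ring of a clock at $i$, a fair coin decides whether the letters in positions $i,i+1$ are sorted increasingly or decreasingly, and a forbidden result is rejected.

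These updates preserve the order. Indeed, without rejection they replace $n_j(i)$ by
$$\min(n_j(i-1)+1,n_j(i+1))\quad\hbox{or}\quad\max(n_j(i-1),n_j(i+1)-1).$$
Only a decreasing sort can be rejected, and rejection in the upper word is harmless. Suppose that it is rejected in the lower word, and let $\tilde n_j$ be the rejected values at position $i$. There is $j<m$ with $2\tilde n_j=\tilde n_{j-1}+\tilde n_{j+1}-1$, and rejection merely replaces $\tilde n_j$ by $\tilde n_j+1$. The new values of the upper word dominate $\tilde n$ and are concave in $j$. So their $j$-th coordinate is at least $\tilde n_j+1$, as required.

Let $T^+$ be the tableau filled row by row, which is maximal. The chain from any starting point is dominated by the chain from $T^+$. The latter is stochastically dominated by any version in which a set of updates, independent of the coins, is omitted. This is the censoring inequality of Peres and Winkler \cite{pw}, used similarly in \cite{lac}. Its proof applies because each update is monotone, is reversible, and averages over totally ordered classes. Hence it maps a law with increasing density to a stochastically smaller law with increasing density.

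{\em Coupling.} Run the dynamics with the same clocks and coins on two words of length $2N$. The first consists of $N$ blanks followed by $T^+$. The second consists of a uniform tableau followed by $N$ blanks. The first word is below the second, and stays so.

In each word, the positions of the blanks evolve autonomously, as the chain on two disjoint chains of length $N$. Apply Lemma 3 to $\sum_i|n_m(i)-i/2|$, whose mean at equilibrium is $O(N^{3/2})$. For $s\geq s_0$, with probability at least $1-e^{-cN}$, both words satisfy $\max_i|n_m(i)-i/2|\leq\delta N/4$.

Now erase the blanks. On this event, each entry of the first row of the first tableau is at least the corresponding entry of the second, minus $\delta N/2$. Given the motion of its own blanks, each tableau follows the original dynamics with some updates omitted. So the second tableau is uniform, and the first dominates $X_s$ stochastically. Having a small entry in the first row is an increasing event. The equilibrium bound now gives the result.
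\epf

\subsection{Typical tableaux}

For a polynomial $\varphi$, put
$$\Delta_i(\varphi)=\varphi(x_{a_i})-\int\varphi\,dp_{\lambda_i}.$$
Under $\pi$ these are reversed martingale differences. Let $\cG$ be the set of tableaux which satisfy the conclusion of Lemma 4 with $\theta=N^{-1/2}$, as well as
$$
\Big|\sum_{l\geq i}\Delta_l(x^j)\Big|\leq B^jN^{3/4}\quad\hbox{for all }1\leq i,j\leq N.
$$
By Lemma 4 and Azuma's inequality, $\pi(\cG)\to1$. We call $T$ {\em $\delta$-typical} if it satisfies \eqref{sides} and ${\rm dist}(T,\cG)\leq\delta N^2$. Lemma 3 gives $\bbe_\pi{\rm dist}(\cdot,\cG)=O(N^{3/2})$. By Lemmas 3 and 5, for large $N$ and any initial law,
\begin{equation}\label{typ}
\bbp(X_s\hbox{ is not $\delta$-typical})\leq N^{-3}\quad\hbox{for all }s\geq s_0(\delta).
\end{equation}
Counting the pairs of cells whose relative order differs, we also have
\begin{equation}\label{close}
|\lambda_i(T)\setminus\lambda_i(T')|^2\leq{\rm dist}(T,T').
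\end{equation}

\begin{lem}
For every $\varepsilon>0$ there are $\delta>0$ and $j_0,C_\varepsilon<\infty$ with the following property. If $N$ is large, $T$ is $\delta$-typical, $p=p_{\lambda_i(T)}$ and $\int\rho\,dp=0$, then

(i) there is a function $\tilde\rho$ with
$$\int(\rho-\tilde\rho)^2dp\leq\varepsilon\cE,\qquad\|\tilde\rho\|_\infty\leq C_\varepsilon\sum_{j=1}^{j_0}\Big|\int x^j\rho\,dp\Big|;$$

(ii) $\chi^2\leq(\sigma^2+\varepsilon)\cE$.
\end{lem}

\pf
Consider a sequence of such data with $N\to\infty$ and $\delta\to0$, along which $t$ and $y$ converge. A corner of $\lambda_i$ has an entry $\leq i$ and, unless $i=N$, a neighbour with an entry $>i$. By \eqref{sides}, every limit point of the supports of $p$ lies in the support of $\nu_t$. In particular, if $t\to0$ or $1$, the supports shrink to a point. Otherwise \eqref{close}, \eqref{Y} and \eqref{loop} show that $p\to\nu_t$ weakly.

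The law $\nu_t$ gives mass at least $c\eta^{3/2}$ to every interval of length $\eta\leq1$ centred in its support. So for fixed $\eta$, small $\delta$ and large $N$,
$$
p([x-\eta,x+\eta])\geq m_\eta:=c\eta^{3/2}\quad\hbox{for all $x$ in the support of $p$},
$$
with $c$ independent of $\eta$. Put $K(x)=(1-|x|/2\eta)_+$ and
$$
\rho^\eta(x)=\frac{\int K(x-x')\rho(x')dp(x')}{\max\big(m_\eta/2,\int K(x-x')dp(x')\big)}.
$$
On the support of $p$ this is an average of $\rho$. Jensen's inequality gives
\begin{equation}\label{smooth}
\int(\rho-\rho^\eta)^2dp\leq\frac{8\eta^2}{m_\eta}\,\cE\leq C\sqrt\eta\,\cE.
\end{equation}
Replace $K$ in the numerator by a polynomial which is within $\eta m_\eta$ of it on $[-2B,2B]$. This changes $\rho^\eta$ by at most $2\eta\chi$. Since $\chi^2\leq2B^2\cE$, we obtain (i) by taking $\eta$ small.

Suppose that (ii) fails along a sequence as above, with $\chi=1$. Then $\cE\leq1/\varepsilon$, so the supports do not shrink to a point, and the limit of $t$ lies in $(0,1)$. Along a subsequence, $\rho^\eta$ converges uniformly for each $\eta\in\{1,1/2,1/3,\ldots\}$. By \eqref{smooth}, these limits converge in $L^2(\nu_t)$ as $\eta\to0$, to a function $f$ of mean $0$ and variance $1$. Replace the kernel $(x-x')^{-2}$ in $\cE$ by $((x-x')^2+u)^{-1}$, pass to the limit, and let $u\to0$. This gives
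$$
\iint\Big(\frac{f(x)-f(x')}{x-x'}\Big)^2d\nu_t\,d\nu_t\leq\frac1{\sigma^2+\varepsilon}.
$$
But the free Poincar\'e inequality \cite{bia} bounds this integral below by $\sigma^{-2}{\rm Var}_{\nu_t}f$. Indeed, the Chebyshev polynomials diagonalize this form, with eigenvalues $j/\sigma^2$, $j\geq0$. This is a contradiction.
\epf

\section{Asymptotic results}

The operator \eqref{op} has regular singular points at $0$ and $1$, with exponents $3/2$ and $-1/2$. So its ground state is $\sigma^3g$, with $g$ positive and analytic on $[0,1]$. The eigenvalue equation reads
\begin{equation}\label{ode}
\sigma^2g''+3(1-2t)g'-6g=-\Lambda\sigma^2g.
\end{equation}

\subsection{Uniform integrability}

We first show that large values of $\rho$ contribute little to \eqref{U}. The reason is that a large drift would persist for a macroscopic number of removals, which typicality forbids.

\begin{lem}
Let $\vartheta,\varepsilon'>0$, and put $\zeta^2=\int\rho^2{\bf 1}_{\{|\rho|>\vartheta\}}dp$. There is $\delta>0$ such that for large $N$, uniformly over the laws $\mu$ which give mass at least $1-N^{-3}$ to the $\delta$-typical tableaux,
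$$\sum_i\bbe\zeta^2\leq\varepsilon'D+o(1).$$
\end{lem}

\pf
Choose a small $\varepsilon$ and apply Lemma 6. Since $\chi^2\leq N$ by Lemma 1, the shapes $\lambda_i$ to which Lemma 6 does not apply contribute $o(1)$. By part (ii) and \eqref{U}, the indices $i\leq\varepsilon N$ contribute at most $50\varepsilon D+o(1)$. For the others we use
\begin{equation}\label{zeta}
\zeta^2\leq4\int(|\rho|-\vartheta/2)_+^2dp\leq8\varepsilon\cE+8\big(\|\tilde\rho\|_\infty-\vartheta/2\big)_+^2.
\end{equation}
In the rest of the proof, $C$ may depend on $\varepsilon$ but not on $\delta$ or on the number $\eta$ introduced below.

Fix $\varphi=x^j$ with $j\leq j_0$. Put $\beta_i=\bbe[\Delta_i(\varphi)|\cF_i]$, so that $\int\varphi\rho\,dp=\beta_i+O(h)$. By \eqref{Y} and Cauchy's formula on $|z|=2B$, removing a cell changes $\int\varphi\,dp$ by $O(1/N)$ as long as $t\geq\varepsilon/2$. In that range,
$$
\Delta_{i-1}-\Delta_i=(\varphi_b-\varphi_a)-N^{-1/2}\xi\varphi'(x_a)+O(1/N).
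$$
The left side has mean zero under $P$. Apply $\bbe_Q-\bbe_P$ to the three terms on the right. The first is odd under $\tau$, and Lemma 2 handles the other two. We get
\begin{equation}\label{drift}
\big|\bbe[\beta_{i-1}|\cF_i]-\beta_i\big|\leq Ch_i+\frac CN\big(\sqrt{U_i}+U_i\big).
\end{equation}

Let $0<\eta\leq\varepsilon/2$ and $L=\lfloor\eta N\rfloor$. For $i>\varepsilon N$, let $M_i$ be the average of $\Delta_l(\varphi)$ over $i-L<l\leq i$. With sums over the same range, \eqref{drift} and the boundedness of $\varphi$ give
$$
\big|\beta_i-\bbe[M_i|\cF_i]\big|\leq C\min\Big(1,\sum_l\bbe\Big[h_l+\frac{\sqrt{U_l}+U_l}N\,\Big|\,\cF_i\Big]\Big).
$$
Use $\min(1,u+v)^2\leq2u^2+2v$, where $v$ collects the terms $U_l/N$. By Cauchy--Schwarz and \eqref{U},
$$
\sum_{i>\varepsilon N}\bbe\big(\beta_i-\bbe[M_i|\cF_i]\big)^2\leq C\eta D.
$$
On a $\delta$-typical tableau, the definition of $\cG$, \eqref{close} and \eqref{Y} give $|M_i|\leq C\sqrt\delta/\eta+o(1)$. For small $\delta$ this is less than $\vartheta/(2j_0C_\varepsilon)$. The last term of \eqref{zeta} then contributes at most $C(\eta+N^{-2})D+o(1)$. It remains to choose $\varepsilon$, $\eta$ and $\delta$ small, in this order.
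\epf

\subsection{Proof of Theorem 1: the upper bound}

\begin{prop}
For every $\Lambda'\in(0,\Lambda)$ there is $\delta>0$ such that the following holds for large $N$. If $\mu$ gives mass at least $1-N^{-3}$ to the $\delta$-typical tableaux, then
$$\Lambda'H(\mu)\leq D(\mu)+1.$$
\end{prop}

\pf
We sum \eqref{key} again, now with a weight.

{\em The weight.} Put $\omega=t^3/(1-t)$. By \eqref{ode}, the function $G_*=(1-t)^2g$ satisfies $(\omega G_*')'=-\Lambda\omega G_*$. Hence $G_*'<0$ on $(0,1)$. Let $G$ be the solution of $(\omega G')'=-\Lambda'\omega G$ with $G\sim(1-t)^2$ at $t=1$. Then
$$
\omega(G'G_*-GG_*')(t)=-(\Lambda-\Lambda')\int_t^1\omega GG_*.
$$
Starting from $t=1$, we see that $G/G_*$ is positive and decreasing on $(0,1)$. So $G>0$ and $G'<0$. The exponents of the equation at $t=0$ are $0$ and $-2$. Since the right side above does not vanish at $0$, we have $G\sim ct^{-2}$ and $G'\sim-2ct^{-3}$ there. Thus $w=-\Lambda'G/G'$ is positive on $(0,1)$, and $w/\sigma^2$ extends continuously to $[0,1]$. It satisfies
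\begin{equation}\label{ric}
\Big(\frac2t+\frac1{\sigma^2}\Big)w-w'-w^2=\Lambda',
\end{equation}
so $w\in C^1[0,1]$.

{\em Quadratic approximation.} Fix $\vartheta\in(0,1/2)$. Take $\delta$ so small that Lemma 6 holds with $\varepsilon=\vartheta$ and Lemma 7 holds with $\varepsilon'=\vartheta^2$. We write ${\rm Err}$ for any quantity bounded by $C\vartheta D+o(1)$ for large $N$, with $C$ independent of $\vartheta$. Thus $\sum_i\bbe\zeta^2$ and $\sum_i\bbe\zeta\chi$ are both ${\rm Err}$.

Taylor's formula gives $|H(\bar q|p)-\chi^2/2|\leq\vartheta\chi^2+\zeta^2$. With \eqref{qq} and \eqref{U}, this yields
\begin{equation}\label{quad}
\sum_i\big|e_i-\tfrac12\bbe\chi^2\big|={\rm Err}.
\end{equation}
Next, let $\rho^0=\rho{\bf 1}_{\{|\rho|\leq\vartheta\}}$ and $f=(\rho^0_a-\rho^0_b)^2$. Under both $P$ and $Q$, the function $f$ has mean at most $C\chi^2$ and $L^2$ norm at most $C\vartheta\chi$. We have
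\begin{align*}
J&\leq\bbe_Qf+C\chi(\vartheta\chi+\zeta),\\
\bbe_Qf&\leq\bbe_Pf+C\vartheta\chi\sqrt{H(Q|P)},\\
\bbe_Pf&\leq\bbe_P(r_a-r_b)^2+C\chi\zeta=2\chi^2+2(1-Z)+C\chi\zeta.
\end{align*}
The first line holds because $\|\log r-\rho^0\|_{L^2(\bar q)}\leq C\vartheta\chi+\zeta$. The second holds because relative entropy dominates the squared Hellinger distance. Now $\sum_i\bbe H(Q|P)\leq2H\leq CD$, and $w^2(1-Z)\leq CU/N$ by \eqref{Z}. Therefore
\begin{equation}\label{J}
\sum_iw^2\,\bbe J\leq2\sum_iw^2\,\bbe\chi^2+{\rm Err}.
\end{equation}

{\em Summation.} Multiply \eqref{key} by $Nw(i/N)$ and sum over $i$. By summation by parts and \eqref{quad}, the left side is $\frac12\sum_iw'\,\bbe\chi^2+{\rm Err}$. On the right side, \eqref{Z}, Lemma 6 (ii) and $w\leq C\sigma^2$ give
$$
\sum_iNw\,\bbe(1-Z)\geq\sum_i\Big(\frac1t+\frac1{2\sigma^2}\Big)w\,\bbe\chi^2-{\rm Err}.
$$
Moreover $\sum_iNw\,\bbe h^2={\rm Err}$, and $Nwh\sqrt J\leq N^2h^2+w^2J/4$. Using \eqref{J}, then \eqref{ric} and \eqref{quad}, we obtain
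$$
D\geq\frac12\sum_i\Big[\Big(\frac2t+\frac1{\sigma^2}\Big)w-w'-w^2\Big]\bbe\chi^2-{\rm Err}=\Lambda'H-{\rm Err}.
$$
Apply this with a slightly larger $\Lambda'$ and a small $\vartheta$.
\epf

By \eqref{diss}, \eqref{typ} and Proposition 1, we have $\frac d{ds}H(\mu_s)\leq1-\Lambda'H(\mu_s)$ for $s\geq s_0$. Before time $s_0$ the entropy is nonincreasing. So for every $\Lambda'\in(0,\Lambda)$ there is $C$ such that, for large $N$ and every initial law,
\begin{equation}\label{decay}
H(\mu_s)\leq C\big(e^{-\Lambda's}H(\mu_0)+1\big),\qquad s\geq0.
\end{equation}
Since $H(\mu_0)\leq N\log N$, the entropy is bounded at time $\log(N\log N)/\Lambda'$. By Theorem 2, it tends to $0$ after a further time $\log\log N$. Pinsker's inequality gives the upper bound.

\subsection{Proof of Theorem 1: the lower bound}

As in Wilson's method \cite{wil}, we follow a statistic which is close to an eigenfunction. Let $\Gamma_i$ be the sum of the contents of the cells of $\lambda_i$. Put $W=\sigma^2g$ and
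$$
\Phi=N^{-2}\sum_{i=1}^NW(i/N)\,\Gamma_i.
$$
This function is $CN^{-3/2}$-Lipschitz. By Lemma 3, its variance is bounded under $\pi$, and at all times from a deterministic starting point.

\begin{lem}
If $\lambda$ is $\gamma$-regular, $\gamma^2N\geq1$ and $\int\rho\,dp=0$, then
$$
\Big|\sigma^2\sum_{a\neq b}p_ap_b\frac{d^2}{d^2-1}\partial\rho-\int x\rho\,dp\Big|\leq C\gamma^{1/4}\big(\chi+\sqrt\cE\big).
$$
Moreover, every interval of length $\gamma$ has $p$-mass at most $C\gamma/\sigma^2$.
\end{lem}

\pf
For $|x|\leq B$, write $S=S_\lambda(x+{\rm i}\gamma)$ and $I=|\im S|$. By \eqref{loop}, $\sigma^2|S|\leq C$. Since $p([x-\gamma,x+\gamma])\leq2\gamma I$, the second assertion follows.

Put $v=x_a-x_b$. Then $d^2/(d^2-1)$ differs from $v^2/(v^2+\gamma^2)$ by at most $C\gamma^2/(v^2+\gamma^2)$. By Cauchy--Schwarz, replacing one by the other costs at most
$$C\sigma^2\Big(\gamma\,\cE\int I\,dp\Big)^{1/2}\leq C\sqrt{\gamma\cE}.$$
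After this replacement, the first term of the statement is $2\sigma^2\int\rho\re S\,dp$. It remains to show that the bounded function $\ell=2\sigma^2\re S-(x-ty)$ satisfies $\int\ell^2dp\leq C\sqrt\gamma$.

The imaginary part of \eqref{loop} gives $|\ell|I\leq\gamma|S|+\gamma\leq\sqrt{\gamma I}+\gamma$. So $|\ell|\leq2\gamma^{1/4}$ where $I\geq\sqrt\gamma$. An interval of length $\gamma$ which meets $\{I<\sqrt\gamma\}$ has mass at most $2\gamma^{3/2}$. Hence this set has mass at most $C\sqrt\gamma$.
\epf

\begin{prop}
Under the assumptions of Lemma 4,
$$
\Big|\bbe_\mu\cL\Phi+\frac\Lambda2(\bbe_\mu\Phi-\bbe_\pi\Phi)\Big|\leq C\Big(1+\gamma^{1/4}\sqrt{D(\mu)}+\frac{D(\mu)}{\sqrt N}\Big).
$$
\end{prop}

\pf
Expanding \eqref{kerov} at infinity gives $\sum_ap_ac_a=2\Gamma_i/i$. So $\bbe_P\xi=2\Gamma_i/(i(i-1))$ by \eqref{A}. Let $\iota$ be the indicator that $\lambda_i$ is not $\gamma$-regular, and put
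$$E_i=h+U+(\gamma^{1/4}+\iota)\sqrt U.$$
We claim that
\begin{equation}\label{claim}
\sigma^2\sqrt N(\bbe_Q\xi-\bbe_P\xi)=(1-2t)\int x\rho\,dp+O(E_i).
\end{equation}
If $\iota=1$ or $U\geq1$, this follows from Lemma 2. Otherwise $Z\geq1/2$, and we only have to examine the first two terms of \eqref{adj}, with $\varphi=1$. By \eqref{A} and Lemma 8,
$$2\sigma^2A(\rho)=\big(2(1-t)-1\big)\int x\rho\,dp+O(\gamma^{1/4}\sqrt U).$$
By Lemmas 1 and 8, $P^r(\xi\neq0)\leq C\gamma/\sigma^2+4\chi^2$. Bounding the Hellinger distance by $\sqrt k$, we get
$$
\sigma^2\sqrt N\,|\bbe_Q\xi-\bbe_{P^r}\xi|\leq\sigma^2\sqrt{Nk}\,\Big(2\sqrt{P^r(\xi\neq0)}+\sqrt k\Big)\leq C\big(\sqrt{\gamma U}+U\big).
$$
This proves \eqref{claim}.

Now $\sqrt N\int x\rho\,dp=\bbe[\Gamma_i-\Gamma_{i-1}|\cF_i]-2\Gamma_i/i+O(\sqrt Nh)$. Since $|\Gamma_i|\leq i(i-1)/2$, it follows that
$$
N\sigma^2\,\bbe\xi_i=\frac2N\bbe\Gamma_i+(1-2t)\bbe(\Gamma_i-\Gamma_{i-1})+O\big(1+\sqrt N\,\bbe E_i\big).
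$$
The same holds under $\pi$, with $E_i=0$. On the other hand, the definition of the dynamics gives
$$
\cL\Gamma_{i-1}=\tfrac{N^2}2\big(\Gamma_i-2\Gamma_{i-1}+\Gamma_{i-2}-\xi_i\big).
$$
Put $v_i=\bbe_\mu\Gamma_i-\bbe_\pi\Gamma_i$. Then $v_0=v_1=v_N=0$ and $v_i=O(N^{3/2})$. Subtract $\bbe_\pi\cL\Phi=0$ and sum by parts. The discretization errors are $O(1)$, and we obtain
$$
\bbe_\mu\cL\Phi=\frac1{2N^2}\sum_iv_i\big[W''+((1-2t)g)'-2g\big](i/N)+O\Big(1+N^{-1/2}\sum_i\bbe E_i\Big).
$$
By \eqref{ode}, the bracket equals $-\Lambda W$. Finally $\sum_i\bbe\iota\leq C\gamma N$ by Lemma 4. So \eqref{U} and Cauchy--Schwarz give the stated bound on the error.
\epf

Fix $\varepsilon\in(0,1)$, and put $\theta=N^{-\varepsilon/4}$ and $\gamma=\theta^\alpha$. Define an initial law $\mu_0$ by removing the corners successively with the probabilities
$$
p_a\Big(1-\frac\theta{2B}\Big(x_a-\int x\,dp\Big)\Big).
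$$
Then $H(\mu_0)\leq N\theta^2$, so Lemma 4 and Proposition 2 apply to $\mu_s$ for all $s$. For $\mu_0$, the numbers $v_i$ satisfy $v_N=0$ and
$$
v_{i-1}=\Big(1-\frac2i\Big)v_i+\frac{\theta\sqrt N}{2B}\,\bbe_{\mu_0}{\rm Var}_{p_{\lambda_i}}(x).
$$
By Lemma 4 and the second assertion of Lemma 8, the last expectation is at least $c$ when $1/2\leq t\leq3/4$. So all the $v_i$ are nonnegative, and $v_i\geq c\theta N^{3/2}$ when $1/4\leq t\leq1/2$. Hence the function $\phi(s)=\bbe_{\mu_s}\Phi-\bbe_\pi\Phi$ satisfies $\phi(0)\geq c\theta\sqrt N$.

Take $\Lambda'=(1-\alpha\varepsilon/16)\Lambda$. By \eqref{diss} and \eqref{decay},
$$
\int_j^{j+1}D(\mu_s)\,ds\leq H(\mu_j)\leq C\big(N\theta^2e^{-\Lambda'j}+1\big).
$$
Integrating Proposition 2 over unit intervals gives
$$
\phi(s)\geq\theta\sqrt Ne^{-\Lambda s/2}\Big(c-C(s+1)\gamma^{1/4}e^{(\Lambda-\Lambda')s/2}-C\theta\Big)-C.
$$
At $s=(1-\varepsilon)\Lambda^{-1}\log N$ we have $e^{(\Lambda-\Lambda')s/2}\leq\gamma^{-1/8}$. Therefore $\phi(s)\geq cN^{\varepsilon/4}$ for large $N$. Some deterministic starting point does at least as well as the average over $\mu_0$. The variances of $\Phi$ being bounded, Chebyshev's inequality shows that $d_N(s)\to1$. This completes the proof of Theorem 1.\epf

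\section{Concluding remarks}

Our proof locates the cutoff but does not determine its window. We expect the window to be of order $N^3$ steps.

We have not treated rectangles whose sides have different orders of magnitude. If $m\ll n$, the rows should first relax like independent chains, and feel the order relations only at a later stage. This heuristic leads to the following interpolation between \cite{yang} and Theorem 1.

\begin{conj}
If $2\leq m\leq n$ and $n\to\infty$, then $(X_s)$ has a cutoff at time
$$
\frac1{\pi^2}\log\frac nm+\frac2\Lambda\log m.
$$
\end{conj}

Other shapes also remain open. Inequality \eqref{key} holds for every diagram. However, the limiting law of the corners is then no longer semicircular, and the analogue of \eqref{op} should be an operator in both variables $x$ and $t$.

\end{document}
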